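\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,dsfont}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\1}{\mathds{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cable}{\widetilde{\Z}^d}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tC}{\widetilde{\mathcal{C}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
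\newcommand{\ar}{\leftrightarrow}
\newcommand{\IIC}{\textup{IIC}}
\newcommand{\Reff}{R_{\textup{eff}}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The Alexander-Orbach conjecture in every dimension]{The Alexander-Orbach conjecture for the Gaussian free field holds if and only if $d\ge 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alexander and Orbach predicted that the random walk on a large critical percolation cluster has spectral dimension $4/3$. Ganguly and Nam confirmed this for the incipient infinite cluster of the Gaussian free field on the cable graph of $\Z^d$ when $d>20$. We decide the conjecture for this model in every dimension $d\ge3$. For all $d\ge6$, including the upper critical dimension $d=6$, the return probability, the exit times and the range of the walk have their mean field orders almost surely, up to logarithmic factors. For $d=3,4,5$ the conjecture is false: there is $\delta>0$ such that, almost surely, intrinsic balls of large radius $r$ have volume at least $r^{2+\delta}$, and the return probability at large times $2n$ is at most $n^{-2/3-\delta}$.
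\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The random walk on a critical percolation cluster, de Gennes' ant in the labyrinth, is slowed down by dead ends of every size. The slowdown is measured by the spectral dimension $d_s$, defined through the return probability by $p_{2n}(0,0)=n^{-d_s/2+o(1)}$. The Alexander-Orbach (AO) conjecture \cite{AO} states that $d_s=4/3$ on the incipient infinite cluster (IIC), whatever the dimension of the lattice.

The rigorous study of this walk began with Kesten \cite{Ke}. Barlow, J\'arai, Kumagai and Slade \cite{BJKS} reduced the conjecture to volume and resistance estimates, and proved it for spread-out oriented percolation in high dimensions. Kozma and Nachmias \cite{KN} proved it for bond percolation in high dimensions, where a scaling limit for the walk is now known as well \cite{CCF}. Below six dimensions the conjecture is expected to fail. This does not follow from the failure of other mean field exponents, since $d_s$ depends only on the ratio of the volume and resistance exponents. Results in this direction are available for the trace of branching random walk \cite{JN} and for hierarchical lattices \cite{Ne}.

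This article concerns the critical level set of the Gaussian free field (GFF) on the cable graph of $\Z^d$. Lupu \cite{Lu} identified its clusters with those of a loop soup and computed the two-point function. Werner \cite{We1} predicted that its behavior changes at $d=6$. Cai and Ding \cite{CD1,CD2} confirmed this for the one-arm probability, which has order $N^{1-d/2}$ for $d<6$ and $N^{-2}$ for $d>6$. The IIC was constructed in \cite{CD3} for $d\ne6$, and in \cite{We2} for all $d\ge3$. The dimension of its cut edges was found in \cite{CD4} for $d\neq6$.

The closest earlier work is that of Ganguly and Nam \cite{GN}, who proved the AO conjecture for this model when $d>20$ by tree expansions around triples of loops. Ganguly and Jing \cite{GJ} then obtained the chemical one-arm exponent, and the quadratic relation between chemical and Euclidean distances, throughout the range $d>6$. Both papers work in the regime where the triangle diagram converges, which excludes $d\le6$.

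\medskip
\emph{We show that the AO conjecture holds for this model when $d\ge6$, and that it fails when $d=3,4,5$.}

\subsection{Models}
Let $d\ge3$, and let $\cable\subset\mathbb R^d$ be the union of the unit segments joining neighboring points of $\Z^d$. Let $G$ be the Green's function of the Dirichlet form $\cD(f)=\int_{\cable}|f'|^2$, so that $G(x,y)\asymp(1+|x-y|)^{2-d}$. The GFF $\phi$ is the continuous centered Gaussian field on $\cable$ with covariance $G$. Given its values on $\Z^d$, it consists of independent standard Brownian bridges on the edges. This normalization differs from that of \cite{GN} by a scaling which does not affect the clusters.

We write $x\ar y$ if $x$ and $y$ are connected in $\{\phi>0\}$. An edge is \emph{open} if $\phi$ has no zero on it. Let $\tC$ be the component of the origin in $\{\phi>0\}$, and let $\cC$ be the graph formed by the vertices and the full edges of $\tC$. We denote the intrinsic distance in $\{\phi>0\}$ by $\rho$. The sets of vertices at distance at most $r$ and exactly $r$ from $x$ are $B(x,r)$ and $\partial B(x,r)$.

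Let $\P^x=\P(\,\cdot\mid 0\ar x)$. As $|x|\to\infty$, the law of each ball of $\cC$ around the origin under $\P^x$ converges (see Lemma \ref{iic}). The limit defines a law $\P_{\IIC}$ on infinite connected graphs. This is the measure studied in \cite{GN}.

\subsection{Main results}
Let $(X_n)$ be the simple random walk on $\cC$ started at the origin. Let $p_n$ be its transition probabilities, and let $\tau_r$ be its hitting time of $\partial B(0,r)$. We write $P$ and $E$ for probability and expectation over the walk alone.

\begin{maintheorem}\label{main1}
Let $d\ge6$. There is $C=C(d)$ such that the following holds for $\P_{\IIC}$-almost every graph and almost every trajectory of the walk. For all large $n$, each of the quantities
\[
n^{2/3}\,p_{2n}(0,0),\qquad n^{-3}\,E\tau_n,\qquad n^{-2/3}\,|\{X_1,\dots,X_n\}|
\]
lies between $(\log n)^{-C}$ and $(\log n)^{C}$. In particular $d_s=4/3$.
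\end{maintheorem}

\begin{maintheorem}\label{main2}
Let $d\in\{3,4,5\}$. There is $\delta>0$ such that $\P_{\IIC}$-almost surely, for all large $r$ and $n$,
\[
|B(0,r)|\ge r^{2+\delta}\qquad\text{and}\qquad p_{2n}(0,0)\le n^{-2/3-\delta}.
\]
In particular the AO conjecture is false in these dimensions.
\end{maintheorem}

Thus the conclusion of \cite[Theorem 1]{GN} holds exactly when $d\ge6$. We have not optimized the logarithmic factors in Theorem \ref{main1}. For $d\le5$ we neither compute the spectral dimension nor prove that it exists. For $d\ne6$, conditioning on a connection to the boundary of a large box gives the same IIC \cite{CD3}, so the theorems apply to that construction too.

\subsection{Idea of proofs}
We work directly with the field and use no diagrammatic expansion.

\medskip\noindent\textbf{Volume growth in all dimensions.}
Explore the cluster by intrinsic balls, and let $e(z)$ be the harmonic measure of a point $z$ at the moment of its discovery. The conditional expectation $F_t$ of the unexplored mass is the sum of $\phi_ze(z)$ over the frontier. Its quadratic variation grows at the rate $\sum e(z)^2$. By the Cauchy-Schwarz inequality, $F_t$ fluctuates quickly when the frontier is small, and then the cluster soon dies. Ding and Wirth \cite{DW} introduced this mechanism to bound chemical distances in the plane, and noted that it gives bounds for $d\ge3$ too. We use it to show that intrinsic balls have volume at least $r^2$, up to logarithms.

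\medskip\noindent\textbf{Random cutsets for $d\ge6$.}
The cluster of the origin above a small level $\eta$ has capacity about $\eta^{-2}$ under $\P_{\IIC}$. For $d\ge6$ its volume has the same order, up to logarithms. We show that only polylogarithmically many of its boundary edges lead far away. These edges form a cutset, and $\phi$ drops to $\eta$ on each of them. Given the graph $\cC$, a specified edge has such a drop with probability about $\eta$. The cutset is therefore spread over about $1/\eta$ locations, and this forces a resistance of about $1/\eta$.

\medskip\noindent\textbf{A polynomial gain for $d\le5$.}
The Cauchy-Schwarz inequality above is sharp only if $e$ is roughly constant on the cluster. We show that for $d\le5$ the volume measure and the measure $e(z)^2dz$ are far from each other. Suppose that the harmonic average of the explored field near a box becomes $R$ times larger than usual. Then the expected volume in the box is multiplied by $R$. The integral of $e^2$ over the box is an increment of capacity, and it obeys a bound which does not depend on $R$. Repeating this comparison over all scales gains a power. The passage from one scale to many is in the spirit of dimension estimates for harmonic measure such as \cite{Bo}.

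\subsection{Organization of the article}
Section \ref{sec2} collects facts about the field and the IIC. Section \ref{sec3} proves the volume bound valid in all dimensions. Section \ref{sec4} treats the resistance for $d\ge6$, and Section \ref{sec5} treats the chemical distance for $d\le5$. Both theorems are deduced in Section \ref{sec6}.

\subsection{Notations}
Let $\B(x,N)=(x+[-N,N]^d)\cap\cable$ and $\B_N=\B(0,N)$. A \emph{cube} of side $L$ is a set $Q=\B(y,L/2)$ with $y\in\Z^d$ and $L$ odd. Its boundary consists of midpoints of edges. We write $Q^\circ$ for its interior and $\frac12Q=\B(y,L/4)$. Integrals $dz$ are taken with respect to length. The Green's function with zero boundary values on $K$ is $G_K$. The equilibrium measure and capacity of $K$ are $\eq_K$ and $\capa(K)$. Positive constants $c,C$ depend only on $d$ unless stated otherwise. We use standard potential theory, in particular Harnack's inequality, from \cite{LL}.

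\section{Preliminaries}\label{sec2}

\subsection{Exploration martingales}\label{sec21}
This subsection also applies to the field on a subgraph with zero boundary conditions, with the Green's function and capacity of that subgraph.

A random compact connected set $K$ is a \emph{stopping set} if, for every open set $O$, the event $\{K\subset O\}$ is determined by the field on $O$. Let $\cF_K$ record $K$ and the field on it. Let $h_K$ equal $\phi$ on $K$, be harmonic elsewhere, and vanish at infinity. The strong Markov property \cite{Lu,DW} states that given $\cF_K$, the field $\phi-h_K$ is centered Gaussian with covariance $G_K$.

\begin{lemma}\label{mart}
Let $K\subset K'$ be stopping sets, and let $\mu$ be a finite measure with compact support. Put $M=\int h_K\,d\mu$, $M'=\int h_{K'}\,d\mu$ and $\Delta=\iint(G_K-G_{K'})\,d\mu\,d\mu$. For all real $\lambda$,
\begin{equation}\label{exp}
\E[e^{\lambda M'-\lambda^2\Delta/2}\mid\cF_K]=e^{\lambda M}.
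\end{equation}
In particular $\E[M'\mid\cF_K]=M$, and
\begin{equation}\label{moments}
\E[(M')^2-\Delta\mid\cF_K]=M^2,\qquad \E[(M')^3-3M'\Delta\mid\cF_K]=M^3.
\end{equation}
\end{lemma}

\begin{proof}
Compute $\E[\exp(\lambda\int\phi\,d\mu)\mid\cF_K]$ directly, and also by first conditioning on $\cF_{K'}$. This gives \eqref{exp}. Now expand in powers of $\lambda$.
\end{proof}

If $K'$ runs through the growing intrinsic balls of a level set, then $M'$ is a continuous martingale with quadratic variation $\Delta$; see \cite[Section 2]{DW}. If $\mu$ is the equilibrium measure of a fixed compact set containing $K'$, then
\begin{equation}\label{MK}
M=M_K:=\int\phi\,d\eq_K,\qquad \Delta=\capa(K')-\capa(K).
\end{equation}

The cluster $\tC$ is almost surely bounded \cite{Lu}. An \emph{exploration} is a stopping set which contains $0$ and is contained in the closure of $\tC\cup\{0\}$. On $\{\phi_0>0\}$, the harmonic extension from the closure of $\tC$ is $\phi\1_{\tC}$. So for every exploration $K$,
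\begin{equation}\label{mass}
h_K(z)=\E[\phi_z\1_{z\in\tC}\mid\cF_K]\ge0\qquad\text{on }\{\phi_0>0\}.
\end{equation}

\subsection{Isomorphism theorems and connection estimates}
We use the following known results.

\begin{itemize}
\item[(I1)] \emph{Loop soup coupling} \cite{Lu}. Let $\phi^D$ be the field with zero boundary values on $D$. Then $(\phi^D)^2/2$ has the law of the occupation field of those loops of a Poisson loop soup which avoid $D$. In particular there is a coupling with $|\phi^D|\le|\phi|$. Given $|\phi|$, the signs of the clusters are independent and uniform. Also $\P(0\ar x)\asymp G(0,x)$.

\item[(I2)] \emph{Dynkin's isomorphism} \cite[Chapter 8]{MR}. Consider the field on $\cable$, or on a cube with zero boundary values. Take an independent Brownian motion on $\cable$ started at $0$, with exit time $\zeta\le\infty$ from the domain. Normalize its local times $\cL_t=(\cL_t^z)_z$ so that $\E\cL^z_\infty=G(0,z)$. For bounded measurable $F$,
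\[
2\E[\phi_0\phi_yF(\phi^2/2);\,0\ar y]=\E[\phi_0\phi_yF(\phi^2/2)]=\E\int_0^\zeta F(\phi^2/2+\cL_t)\,d\cL_t^y .
\]

\item[(I3)] \emph{The Lupu-Werner formula} \cite[Equation (18)]{LW}. Consider the field on a finite cable graph with nonnegative boundary values on $D_1\sqcup D_2$. Let $g$ be harmonic, equal to $0$ on $D_1$ and to $\phi$ on $D_2$. Let $\partial g(z)$ be the sum of its derivatives at $z$ along the directions leaving $D_1$. Then
\[
\P(D_1\ar D_2)=1-\exp\Big(-2\sum_{z\in\partial D_1}\phi_z\,\partial g(z)\Big).
\]

\item[(I4)] \emph{The one-arm bound} \cite[Theorem 1.1]{CD2}. For $d\in\{3,4,5\}$, we have $\P(0\ar\partial\B_N)\le CN^{1-d/2}$.
\end{itemize}

We also need (I4) with a weight:
\begin{equation}\label{arm}
\E[\phi_0;\,0\ar\partial\B_N]\le CN^{1-d/2},\qquad d\in\{3,4,5\}.
\end{equation}
To see this, condition on $\phi_0^2=t$. The loops through $0$ then decompose into a Poisson process of excursions with intensity proportional to $t$, independent of the other loops (see \cite[Section 1]{We2}). The sign cluster of $0$ reaches $\partial\B_N$ exactly when one of these excursions reaches it, possibly with the help of the other loops. The conditional probability $q(t)$ of this event is therefore increasing and subadditive. Hence $q(t)\le(1+t)q(1)\le C(1+t)\P(0\ar\partial\B_N)$, and \eqref{arm} follows.

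\subsection{The incipient infinite cluster}
The existence of the IIC and part (iii) below are contained in \cite{We2}. We include a short proof in the form that we need.

\begin{lemma}\label{iic}
Let $d\ge3$.
\begin{enumerate}
\item[(i)] There is a constant $c_0$ such that for every exploration $K\subset\B_N$ and every $\mathcal A\in\cF_K$,
$\lim_{|x|\to\infty}\P^x(\mathcal A)=c_0\E[M_K;\mathcal A,\phi_0>0]$.
\item[(ii)] If $\mathcal A$ is determined by the field on $\B_N$, then
$\limsup_{|x|\to\infty}\P^x(\mathcal A)\le CN^{d}\,\P(\mathcal A)^{1/2}$.
\item[(iii)] The measure $\P_{\IIC}$ exists. It has the same null sets as the law of the cluster of the origin in $\{\phi^2/2+\cL_\infty>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $\{\phi_0>0\}$, symmetry gives $\P(0\ar x\mid\cF_K)=\E[\sgn\phi_x\mid\cF_K]$. Given $\cF_K$, the variable $\phi_x$ is Gaussian with mean $h_K(x)$, and its variance tends to $G(0,0)$. The ratio $h_K(x)/G(0,x)$ tends to $M_K$, and for large $|x|$ it is at most $CN^{d-2}\max_{\B_N}|\phi|$. Now apply dominated convergence. The case $K=\{0\}$ gives the normalization.

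(ii) Condition on the field on $\B_N$, and replace it there by its absolute value. This can only increase the probability of $\{x\ar\B_N\}$. That probability then equals the mean of $\sgn\phi_x$, which is at most $CG(0,x)N^{d-2}\max_{\B_N}|\phi|$. Conclude by the Cauchy-Schwarz inequality.

(iii) Let $K$ be the closure of the cluster of the origin inside $\B_N$. Part (i) for this $K$ gives existence, jointly with $\phi_0$. Apply (I2) with $y=x$ to a function $F$ of $|\phi_0|$ and the sign cluster of $0$ inside $\B_N$, and divide by $G(0,x)$. By \eqref{mass}, the left side tends to $2\E[\phi_0M_KF;\phi_0>0]$. The right side tends to $\E F(\phi^2/2+\cL_\infty)$. Indeed, the path conditioned to end at $x$, observed until its last visit to $\B_N$, converges in total variation to the unconditioned path. Comparing with (i), the two laws differ by a density proportional to $|\phi_0|$, which is positive and does not depend on $N$.
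\end{proof}

\section{Volume of intrinsic balls}\label{sec3}

The main result of this section is (W3) below. It is valid for every $d\ge3$.

\begin{proposition}\label{vol}
Let $N$ be large and $\ell=\log N$. With probability at least $1-e^{-c\ell^2}$ the following hold.
\begin{itemize}
\item[(W1)] $|\phi|\le\ell$ on $\B_{3N}$.
\item[(W2)] Every connected set $H$ of vertices of $\B_{2N}$ with $|H|\ge\ell^2$ has $\sum_{y\in H}|\phi_y|\ge c|H|$.
\item[(W3)] $|B(x,r)|\ge r^2/\ell^5$ for every vertex $x\in\B_N$ and every $r\le N$ with $\partial B(x,r)\ne\emptyset$.
\end{itemize}
\end{proposition}

\subsection{Harmonic measure at the time of discovery}\label{sec31}
This subsection also applies in a cube with zero boundary values. Fix a finite set $\Lambda$ of vertices. For a compact set $K$ with finite boundary, put
\[
w_K=\sum_{y\in\Lambda}G_K(\cdot,y),\qquad \cE(K)=\sum_{y\in\Lambda}w_K(y).
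\]
For $z\in\partial K$, let $e_K(z)$ be the sum of the derivatives of $w_K$ at $z$ along the directions leaving $K$. Let $g$ be harmonic off $K$ and vanish at infinity, and let $K\subset K'$. Green's formula gives
\begin{equation}\label{green}
\sum_{y\in\Lambda\setminus K}g(y)=\sum_{z\in\partial K}g(z)e_K(z),\qquad \cE(K)-\cE(K')=\cD(w_K-w_{K'}).
\end{equation}

Assume that $\phi_0>0$. Let $K_t$ be the closure of $\{z\in\tC:\rho(0,z)\le t\}$. The points $z\in\tC$ with $\rho(0,z)=t$ are the \emph{tips} of $K_t$. The field vanishes at all other points of $\partial K_t$. For a tip $z$ of $K_t$, put $e(z)=e_{K_t}(z)$. Define
\[
m(dz)=e(z)^2\1_{z\in\tC}\,dz,\qquad V_t=\sum_{y\in\Lambda}h_{K_t}(y),\qquad F_t=\sum_{y\in\Lambda\setminus K_t}h_{K_t}(y).
\]
Then $V$ is a continuous martingale and $V-F$ is nondecreasing. By \eqref{mass} and \eqref{green},
\begin{equation}\label{Ft}
F_t=\E\Big[\sum_{y\in(\Lambda\cap\cC)\setminus K_t}\phi_y\ \Big|\ \cF_{K_t}\Big]=\sum_{z\text{ tip of }K_t}\phi_z\,e(z).
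\end{equation}
The next lemma is a form of Hadamard's variational formula.

\begin{lemma}\label{hadamard}
For all $s\ge0$ we have $\langle V\rangle_s=\cE(K_0)-\cE(K_s)=m(K_s)$. Moreover, if $Q$ is a cube not containing the origin, then
\begin{align}
m(K_s\cap Q)&\ge\cE(K_s\setminus Q^\circ)-\cE(K_s),\label{hlow}\\
m(Q)&\le\cE(K_s)-\cE(K_s\cup Q)\qquad\text{if }K_s\cap Q=\emptyset.\label{hup}
\end{align}
\end{lemma}

\begin{proof}
Let $K'$ be obtained from $K$ by advancing some boundary points $z$, each interior to an edge, by a small length $t$. The function $w_K-w_{K'}$ is harmonic off $K'$. It equals $te_K(z)$ at the advanced points and vanishes on the rest of $\partial K'$. By \eqref{green},
\[
\cE(K)-\cE(K')=t\sum_ze_K(z)^2+o(t).
\]
Also $|w_K'|\le|\Lambda|$, so $\cE$ is Lipschitz along any family of sets growing at unit speed. Integrating along $(K_t)$ proves the first claim.

For \eqref{hlow}, integrate along $(K_s\setminus Q^\circ)\cup K_t$ for $t\le s$. This set contains $K_t$, so its harmonic measure at a tip $z\in Q^\circ$ is at most $e(z)$. For \eqref{hup}, use $K_s\cup(K_t\cap Q)$ for $t\ge s$. This set is contained in $K_t$, so its harmonic measure at a tip $z\in Q^\circ$ is at least $e(z)$. This family may acquire new components, but they only decrease $\cE$ further.
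\end{proof}

\subsection{Proof of Proposition \ref{vol}}
Property (W1) is a Gaussian tail bound. For (W2), note that the value at a vertex has a bounded conditional density given the values at all other vertices. So if $|H|=k$, the probability that $|\phi|\le a$ on half of $H$ is at most $2^k(Ca)^{k/2}$. There are at most $C^k$ connected sets of size $k$ containing a given vertex. A union bound with $a$ small proves (W2).

For (W3), fix $x$ and $r$. We may assume $r\ge\ell^5$, since $|B(x,r)|\ge r$. Use Section \ref{sec31} with the balls centered at $x$ and $\Lambda=\B_{2N}\cap\Z^d$. Put $\Theta_t=\int_0^tF_s^{-2}\,d\langle V\rangle_s$. By It\^o's formula, $F_t^{1/2}e^{\Theta_t/8}$ is a supermartingale, if we set it to $0$ once $F$ vanishes. By \eqref{Ft}, Lemma \ref{hadamard} and two applications of the Cauchy-Schwarz inequality, as long as $F_t>0$ we have
\[
\Theta_t\ge\int_0^t\Big(\sum_{z\text{ tip of }K_s}\phi_z^2\Big)^{-1}ds\ge t^2\Big(\int_{K_t}\phi_z^2\,dz\Big)^{-1}.
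\]

Suppose that (W1) and (W2) hold, and that (W3) fails for $x$ and $r$. Then $\Theta_{r/2}\ge\ell^3/(8d)$. Also, (W2) applied to the second half of a geodesic shows that the sum of $\phi$ over the vertices of the cluster in $\Lambda\setminus K_{r/2}$ is at least $1$. By \eqref{Ft}, the latter event has conditional probability at most $1\wedge F_{r/2}\le F_{r/2}^{1/2}$. So the probability of failure is at most
\[
\E\big[F_{r/2}^{1/2};\ \Theta_{r/2}\ge\ell^3/(8d),\ \phi_x>0\big]\le e^{-c\ell^3}\,\E[F_0^{1/2};\,\phi_x>0]\le CNe^{-c\ell^3}.
\]
A union bound over $x$ and $r$ completes the proof. \qed

\section{Effective resistance}\label{sec4}

Throughout this section $d\ge6$.

\begin{proposition}\label{resist}
Let $\eta=2^{-k}$ with $k$ large, and put $N=\eta^{-3}$ and $\ell=\log N$. With $\P_{\IIC}$-probability at least $1-C\ell^{-2}$,
\[
|B(0,\ell^{-3}\eta^{-1})|\le4\ell^{14}\eta^{-2}\qquad\text{and}\qquad
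\Reff\big(0,\partial B(0,\lceil\ell^{24}\eta^{-1}\rceil)\big)\ge\ell^{-17}\eta^{-1}.
\]
\end{proposition}

\subsection{Two auxiliary estimates}
The assumption $d\ge6$ is used only in the first of the following two lemmas.

\begin{lemma}\label{volcap}
With probability at least $1-e^{-c\ell^2}$ the following holds.
\begin{itemize}
\item[(W4)] Every connected set $H$ of vertices joined to $0$ in $\{\phi>0\}\cap\B_N$ has $|H|\le C\ell^2\capa(H)$.
\end{itemize}
\end{lemma}

\begin{proof}
All sums are over vertices of $\B_N$. For each $x$, the variance of $\sum_yG(x,y)\phi_y$ is
\[
\sum_{y,y'}G(x,y)G(y,y')G(y',x)\le C\sum_y(1+|x-y|)^{6-2d}\le C\ell.
\]
Given the cluster and the field on it, the terms with $y\notin\cC$ have a symmetric sum. So $\sum_{y\in\cC}G(x,y)\phi_y$ exceeds $\ell^2$ with probability at most $2e^{-c\ell^3}$. If this happens for no $x$, then
\[
\sum_{y\in H}\phi_y=\sum_{x\in H}\eq_H(x)\sum_{y\in H}G(x,y)\phi_y\le\ell^2\capa(H).
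\]
Now use (W2) if $|H|\ge\ell^2$, and $\capa(H)\ge c$ otherwise.
\end{proof}

Let $\cW$ be the event that (W1)--(W4) hold. It is determined by the field on $\B_{3N}$.

\begin{lemma}\label{dip}
For every edge $I\subset\B_N$, on the event that $I$ is an edge of $\cC$,
\[
\P\big(\cW,\ \min\nolimits_I\phi\le\eta\ \big|\ \cC\big)\le C\eta\ell^2 .
\]
\end{lemma}

\begin{proof}
Condition on the signs of all vertices and on the set of open edges. These determine $\cC$. Let $I=[u,v]$. A bridge from $a>\eta$ to $b>\eta$, conditioned to stay positive, stays above $\eta$ with probability
\[
\frac{1-e^{-2(a-\eta)(b-\eta)}}{1-e^{-2ab}}\ge\frac{(a-\eta)(b-\eta)}{ab}\ge1-\frac\eta a-\frac\eta b .
\]
It is thus enough to bound the conditional mean of $1\wedge(\eta/\phi_u)$ given the values at all other vertices, when those adjacent to $u$ lie in $[-\ell,\ell]$.

An open edge $[u,y]$ contributes the factor $1-e^{-2t\phi_y}$ to the conditional density of $t=\phi_u>0$. A closed edge contributes $e^{-2t\phi_y}$ or $1$. So the density is proportional to $q(t)e^{-dt^2+\beta t}$, with $q$ increasing and $|\beta|\le2d\ell$. Dropping $q$ increases the mean of a decreasing function, and leaves a probability density bounded by $C\ell$. The mean is therefore at most $C\ell\eta\log(1/\eta)$.
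\end{proof}

\subsection{Proof of Proposition \ref{resist}}
Put $T=\eta^{-2}$ and $\lambda=\ell^{14}$. The proof has four steps.

\medskip\noindent\textbf{Step 1. A random cutset.}
On $\{\phi_0>\eta\}$, let $\widetilde A$ be the closure of the component of $0$ in $\{\phi>\eta\}$, and let $A$ be its vertex set. For $v\in\cC\setminus A$, let $\cC_v$ be the component of $v$ in the graph $\cC\setminus A$. An \emph{exit} is an edge $[u,v]$ of $\cC$ with $u\in A$ and $v\notin A$. Let $\Pi$ be the set of exits with $|\cC_v|\ge T$. Let $S$ be the union of $A$ and all the sets $\cC_v$ with fewer than $T$ vertices. Then $S$ is connected, and $\Pi$ is the set of edges of $\cC$ leaving $S$. Moreover,
\[
Z:=|A|+\sum_{\text{exits }[u,v]}(|\cC_v|\wedge T)\qquad\text{satisfies}\qquad |S|\le Z,\quad|\Pi|\le Z/T.
\]
Let $\cG=\cW\cap\{\phi_0>\eta,\ Z<\lambda T\}$.

\medskip\noindent\textbf{Step 2. The mean of $Z$.}
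We claim that
\begin{equation}\label{meanZ}
\E[Z\wedge\lambda T;\ \phi_0>\eta]\le C\ell^4/\eta .
\end{equation}
The capacity computations in this step follow \cite{DW,DPR}. Since $\phi=\eta$ on $\partial\widetilde A$, we have $h_{\widetilde A}(x)/G(0,x)\to\eta\capa(\widetilde A)$ as $|x|\to\infty$. Also $\E[h_{\widetilde A}(x);\phi_0>\eta]=\E[\phi_x;\phi_0>\eta]\le CG(0,x)$. Fatou's lemma gives $\E[\capa(\widetilde A);\phi_0>\eta]\le C/\eta$. By (W4),
\begin{equation}\label{meanA}
\E[|A|\wedge\lambda T;\ \phi_0>\eta]\le C\ell^2/\eta .
\end{equation}

Condition on $\cF_{\widetilde A}$, and assume that $|A|\le\lambda T$. The field $\psi=\phi-h_{\widetilde A}$ has zero boundary values on $\widetilde A$, and $\phi\le\psi+\eta$ off $\widetilde A$. Fix a lattice edge $[u,v]$ with $u\in A$ and $v\notin A$. It can be an exit only on the event $\cO$ that $\psi>-\eta$ on $[u,v]\setminus\widetilde A$. Reveal this segment towards $v$, and stop if $\psi$ hits $-\eta$. If it does, the conditional mean of $\psi_v$ is at least $-\eta$. Hence
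\begin{equation}\label{start}
\E[(\psi_v+\eta)\1_{\cO}]\le\E[\psi_v+\eta]=\eta .
\end{equation}

Now remove the segments joining $v$ to $\widetilde A$. Given $\psi_v$, the field on the remaining graph is a GFF independent of $\cO$. Let $\capa'$ and $\eq'$ refer to this graph, with zero boundary values on $\widetilde A$. Let $K'_t$ be the closed ball of radius $t$ around $v$ in $\{\psi>-\eta\}$, using only edges of $\B_N$ with no endpoint in $A$. Test functions which are linear on the edges at $v$ show that
\[
\capa'(\{v\})\le2d,\qquad\capa(K_t')\le\capa'(K_t')+2d.
\]
By \eqref{MK}, the process $\int(\psi+\eta)\,d\eq'_{K'_t}$ is a Brownian motion with drift $\eta$, run with the clock $\capa'(K'_t)-\capa'(\{v\})$. It starts from at most $2d(\psi_v+\eta)$, and it is never negative. A Brownian motion with drift $\eta$ started at $a>0$ stays nonnegative until time $s$ with probability at most $Ca(\eta+s^{-1/2})$. Integrating over $s\le T$ and using \eqref{start}, we get
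\[
\E[(\capa(K'_\infty)\wedge T)\1_{\cO}]\le C+C\eta\,(\eta T+T^{1/2})\le C.
\]
If $[u,v]$ is an exit, then $K'_\infty$ contains a connected subset of $\cC_v$ which contains $v$ and has $|\cC_v|\wedge T$ vertices. On $\cW$ we thus have $|\cC_v|\wedge T\le C\ell^2(\capa(K'_\infty)\wedge T)$. There are at most $2d|A|$ edges to consider, so \eqref{meanZ} follows from \eqref{meanA}.

\medskip\noindent\textbf{Step 3. The event $\cG$ is likely.}
By \eqref{meanZ}, the event $\mathcal A=\{\phi_0>\eta,\ Z\ge\lambda T\}$ has probability at most $C\ell^4\eta/\lambda$. We can decide $\mathcal A$ by exploring $A$ edge by edge, and then each $\cC_v$ up to $T$ vertices, stopping as soon as the count defining $Z$ reaches $\lambda T$. The resulting exploration $K$ meets at most $C\lambda T$ edges, so $\capa(K)\le C\lambda T$. By \eqref{exp} and \eqref{MK}, $\P(M_K>s)\le\exp(-cs^2/(\lambda T))$. Lemma \ref{iic}(i) gives
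\[
\lim_{|x|\to\infty}\P^x(\mathcal A)\le C\ell(\lambda T)^{1/2}\,\P(\mathcal A)+e^{-c\ell^2}\le C\ell^5\lambda^{-1/2}=C\ell^{-2}.
\]
Lemma \ref{iic}(i) also bounds the limiting probability of $\{\phi_0\le\eta\}$, and Lemma \ref{iic}(ii) bounds that of $\cW^c$. So $\limsup\P^x(\cG^c)\le C\ell^{-2}$. Since $\{0\ar x\}$ is determined by $\cC$, Markov's inequality yields
\begin{equation}\label{likely}
\limsup_{|x|\to\infty}\P^x\big(\P(\cG\mid\cC)<1/2\big)\le C\ell^{-2}.
\end{equation}

\medskip\noindent\textbf{Step 4. Conclusion.}
We first bound $r=\max_{v\in S}\rho(0,v)$ on $\cG$. Assume that $r\ge4\lambda$, and put $j=\lfloor r/(4\lambda)\rfloor$. The set $S$ contains a vertex at each distance $0,\dots,r$ from the origin. At most $\lambda$ of its vertices are endpoints of edges of $\Pi$. So there is $v\in S$ such that $\rho(0,v)$ differs by more than $j$ from $0$ and from the distances of all these endpoints. Then $B(v,j)\subset S$ and $\partial B(v,j)\ne\emptyset$. By (W3), $j^2\le\ell^5\lambda T$. Thus on $\cG$,
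\[
r\le C\lambda^{3/2}\ell^{5/2}/\eta<\ell^{24}/\eta .
\]

We now average over the cutset, as in the Nash-Williams inequality for overlapping cutsets in \cite[Section 6]{GN}. Fix a graph $\cC$ with $\P(\cG\mid\cC)\ge1/2$, and define on its vertices
\[
f(v)=\P(\cG,\ v\notin S\mid\cC).
\]
Then $f(0)=0$, and $f(v)\ge1/2$ when $\rho(0,v)\ge\ell^{24}/\eta$. The field takes the value $\eta$ on every edge of $\Pi$. By Lemma \ref{dip}, the increment of $f$ along an edge $I$ satisfies
\[
|\nabla f(I)|\le\P(\cG,\ I\in\Pi\mid\cC)\le C\eta\ell^2 .
\]
The middle terms sum to at most $\lambda$. Hence $\sum_I|\nabla f(I)|^2\le C\eta\ell^{16}$, and the Dirichlet principle gives the resistance bound.

Finally, $f\le1/4$ on $B(0,\ell^{-3}\eta^{-1})$. Each vertex $v$ of this ball therefore has $\P(\cG,v\in S\mid\cC)\ge1/4$. These probabilities sum to at most $\lambda T$, which gives the volume bound. Both bounds concern a ball of fixed radius, so by \eqref{likely} they hold with the stated $\P_{\IIC}$-probability. \qed

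\section{Chemical distance below six dimensions}\label{sec5}

Throughout this section $d\in\{3,4,5\}$, and we put
\[
\nu=\frac{d-2}2,\qquad\alpha=\frac{d+2}4 .
\]
Let $J\ge9$ be an odd integer to be chosen, and let $b=J^3$. Let $U$ be the cube of side $N=b^n$ centered at the origin. We work with the field in $U$ with zero boundary values, and apply Section \ref{sec31} with $\Lambda=U\cap\Z^d$. The symbols $G$ (without a subscript) and $\capa$ still refer to $\cable$. Let $\bE$ denote expectation after weighting the law by $\max(\phi_0,0)$ and normalizing. The weight does not affect conditional expectations given an exploration.

\begin{proposition}\label{dist}
There are $J$ and $\kappa>0$ such that for all $n\ge1$,
\[
\bE\sum_{y\in\cC}\phi_y\,\rho(0,y)\le CN^{2+\alpha-2\kappa}.
\]
\end{proposition}

Without the factor $\rho(0,y)$, the sum has mean of order $N^2$. So the typical chemical distance at Euclidean scale $N$ is at most $N^{\alpha-2\kappa}$. The plain Cauchy-Schwarz inequality would give $N^\alpha$.

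\subsection{A connection estimate}
The next lemma is the only place in this section where $d\le5$ is used. Its proof, which explores the negative clusters and then applies (I3), follows Cai and Ding \cite{CD2}.

\begin{lemma}\label{linear}
Let $D\supset\cable\setminus U^\circ$ be closed with finite boundary. Consider the field with nonnegative boundary values on $D$, and let $h$ be its mean. If $y\in\Z^d$, $L\in\mathbb N$ and $\B(y,4L)\cap D=\emptyset$, then
\[
\P(D\ar\B(y,L))\le CL^\nu h(y).
\]
\end{lemma}

\begin{proof}
Let $K$ be the union of $\B(y,L)$ and the closures of the negative clusters meeting it. This is a stopping set, and $\phi\ge0$ on $\partial K$. Let $g$ be harmonic off $D\cup K$, equal to $\phi$ on $\partial K$, and equal to $0$ on $D$ and on $K\setminus\B(y,L)$. By (I3), the probability in question is at most $2\E\sum_{z\in\partial D}\phi_z\,\partial g(z)$.

Let $x\in\partial\B(y,2L)$. Since $g\le h_K$ off $K$,
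\[
\E g(x)\le\E[\phi_x;\,x\notin K]=h(x)+\E[|\phi_x|;\,x\in K]\le C(h(y)+L^{-\nu}).
\]
For the last term, note that replacing $\phi$ by $\phi-h$ enlarges the negative part of the field, and then use (I1) and \eqref{arm}.

The function $g$ is subharmonic off $D\cup\B(y,L)$. So outside $\B(y,2L)$ we have $\E g\le C(h(y)+L^{-\nu})u$, where $u$ is the probability of hitting $\B(y,2L)$ before $D$. By Green's formula, $\sum_{z\in\partial D}\phi_z\,\partial u(z)$ is the integral of $h$ against the equilibrium measure of $\B(y,2L)$ relative to $D$. By Harnack's inequality this is at most $CL^{d-2}h(y)$. Writing $a=L^\nu h(y)$, the probability is at most $1\wedge Ca(a+1)\le C'a$.
\end{proof}

\subsection{Estimates for a single cube}
Divide $U$ into $b^d$ cubes of side $N/b$, called its children, and continue down to side $1$. From now on $Q$ denotes a cube of this hierarchy. It is \emph{admissible} if its side $L$ is at least $b$ and $0\notin Q$.

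For any cube $Q'$ not containing $0$, let $\cK(Q')$ be the closure of the component of $0$ in $\tC\setminus(Q')^\circ$. Put $\cK(Q')=\{0\}$ if $0\in Q'$. These sets are explorations, and they increase as the cube shrinks.

Fix an admissible cube $Q$ with center $y$. For $i=1,2,3$, let $Q_i$ be the concentric cube of side $L_i=L/J^i$. Thus $Q_3$ is the central child of $Q$. Let $\sigma\le\infty$ be the first time at which the intrinsic ball $K_t$ meets $Q_1$. Define three increasing explorations by
\[
\cK_0=\cK(Q),\qquad\cK_1=\cK(Q)\cup K_\sigma,\qquad\cK_2=\cK(Q_2).
\]
Put $\cF_i=\cF_{\cK_i}$, and
\[
a_i=L_1^\nu\,h_{\cK_i}(y),\qquad\Delta_i=L_1^{d-2}\,(G_{\cK_{i-1}}-G_{\cK_i})(y,y).
\]
Then $a_0,a_1,a_2$ is a nonnegative martingale to which Lemma \ref{mart} applies. We have $\Delta_1\le C$ and $\Delta_2\le CJ^{d-2}$. For $\e>0$, define the $\cF_1$-measurable event
\[
\Gamma=\big\{\e\le a_1\le\e^{-1},\ \ \capa(K_\sigma\cap\tfrac12Q)\ge\e^5L_1^{d-2}\big\}.
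\]
Note that $a_1>0$ forces $\sigma<\infty$. The first lemma bounds $m(Q_3)$ on $\Gamma$, however the exploration continues.

\begin{lemma}\label{shield}
On $\Gamma$ we have $m(Q_3)\le C\e^{-5}\,m(K_\sigma\cap Q)$.
\end{lemma}

\begin{proof}
Put $w=w_{K_\sigma}$ and $\bar w=w_{K_\sigma\setminus Q^\circ}\ge w$. Let $W$ be the minimum of $\bar w$ on $\frac12Q$. In $Q^\circ$, the function $\bar w$ is the sum of a nonnegative harmonic function and of $\sum_{x\in Q\cap\Z^d}G_{\partial Q}(\cdot,x)$. The latter has order $L^2$ on $\frac12Q$. So $W\ge cL^2$, and $\bar w\le CW$ on $\frac12Q$ by Harnack's inequality.

Since $\bar w-w\ge W$ on $K_\sigma\cap\frac12Q$, we get from \eqref{hlow} and \eqref{green} that
\[
m(K_\sigma\cap Q)\ge\cD(\bar w-w)\ge W^2\capa(K_\sigma\cap\tfrac12Q)\ge\e^5W^2L_1^{d-2}.
\]
Next let $0\le\chi\le1$ equal $1$ on $Q_3$, vanish off $Q_1$, and satisfy $|\chi'|\le C/L_1$. The function $w-w_{K_\sigma\cup Q_3}$ is harmonic off $K_\sigma\cup Q_3$, and agrees with $\chi w$ on that set. By \eqref{hup}, the Dirichlet principle and integration by parts,
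\[
m(Q_3)\le\cD(\chi w)=\int(\chi')^2w^2\,dz+\sum_{x\in\Lambda}\chi(x)^2w(x)\le CW^2L_1^{d-2}.\qedhere
\]
\end{proof}

The second lemma says that $\Gamma$ is typical under size-biasing, and that afterwards the harmonic average can become arbitrarily large.

\begin{lemma}\label{trial}
There is $\e=\e(d)>0$ such that for all large $J$ the following hold.
\begin{enumerate}
\item[(a)] If $a_0\le\e^2$, then $\E[a_1\1_\Gamma\mid\cF_0]\ge a_0/2$.
\item[(b)] For every $R\ge1$ there is $p=p(d,J,R)>0$ such that $\P(a_2\ge R\mid\cF_1)\ge p$ on $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We condition on $\cF_0$, and bound the contribution of each way in which $\Gamma$ can fail. By Lemma \ref{linear} and \eqref{moments},
\[
\E[a_1;\,a_1<\e]\le\e\,\P(\sigma<\infty)\le C\e a_0,\qquad
\E[a_1;\,a_1>\e^{-1}]\le\e^2\,\E a_1^3\le C\e^2a_0 .
\]
Next, split according to whether Brownian motion from $y$ first hits $\cK_1$ outside or inside $\frac12Q$. The second case has probability at most $CL_1^{2-d}\capa(K_\sigma\cap\frac12Q)$. This gives
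\[
\Delta_1\le CJ^{2-d}+CL_1^{2-d}\capa(K_\sigma\cap\tfrac12Q).
\]
So if $\e$ is small and $J$ is large, failure of the capacity condition implies $\Delta_1\le\e^4$. Apply \eqref{exp} with $\pm\lambda$, where $\lambda=\e^{-2}$. We get
\[
\E[\sinh(\lambda a_1)e^{-\lambda^2\Delta_1/2}]=\sinh(\lambda a_0)\le2\lambda a_0 .
\]
When $a_1\ge\e$ we have $a_1\le\e\sinh(\lambda a_1)/\sinh(1/\e)$. Hence
\[
\E[a_1;\ a_1\ge\e,\ \Delta_1\le\e^4]\le\frac{Ca_0}{\e\sinh(1/\e)} .
\]
For small $\e$ the three contributions sum to at most $a_0/2$. Since $\E a_1=a_0$, this proves (a).

(b) We condition on $\cF_1$, and assume $\Gamma$. By Lemma \ref{linear}, $\P(a_2>0)\le CJ^{-\nu}a_1\le1/2$ for large $J$. Since $\E a_2=a_1$, it follows that $\E a_2^2\ge2a_1^2$. By \eqref{moments}, $\E\Delta_2\ge\e^2$.

For $\lambda>0$, let $\E^\lambda$ denote expectation under the law tilted by $\exp(\lambda L_1^\nu\phi_y)$. The tilt adds the nonnegative function $\lambda L_1^\nu G_{\cK_1}(y,\cdot)$ to the field. The set $\cK_2$ is increasing in the field, so $\E^\lambda\Delta_2\ge\e^2$. On $\cF_2$ the density of the tilted law is $\exp(\lambda(a_2-a_1)-\lambda^2\Delta_2/2)$. Differentiating \eqref{exp} in $\lambda$ gives
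\[
\E^\lambda a_2=a_1+\lambda\,\E^\lambda\Delta_2\ge\lambda\e^2 .
\]
Take $\lambda=2R/\e^2$. Then
\[
R\le\E^\lambda[a_2;\,a_2\ge R]\le\E[a_2e^{\lambda a_2};\,a_2\ge R]\le\P(a_2\ge R)^{1/2}\,\E[e^{2(\lambda+1)a_2}]^{1/2}.
\]
By \eqref{exp} and the bounds $a_1\le\e^{-1}$ and $\Delta_2\le CJ^{d-2}$, the last expectation is bounded in terms of $d$, $J$ and $R$.
\end{proof}

\subsection{Proof of Proposition \ref{dist}}
We fix $\e$ as in Lemma \ref{trial}. We then choose $J$, $R$ and $p$, in this order. The constants in Steps 1 and 2 do not depend on $J$, $R$ or $p$.

For an admissible cube $Q$, define
\[
\xi_Q=1+p\,\frac{\1_{\Gamma\cap\{a_2\ge R\}}}{\P(a_2\ge R\mid\cF_1)},
\]
with $\xi_Q=1$ off $\Gamma$. Put $\xi_Q=1$ for all other cubes. The variable $\xi_Q$ is $\cF_2$-measurable, and by Lemma \ref{trial}(b),
\begin{equation}\label{xi}
1\le\xi_Q\le2,\qquad\E[\xi_Q-1\mid\cF_1]=p\1_\Gamma .
\end{equation}
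Let $\Xi(z)$ be the product of $\xi_Q$ over the admissible cubes with $z\in Q_3$. Let $k(z)$ be the number of these cubes. We show that $\Xi$ is much larger at a typical point of the cluster than at a typical point for the measure $m$.

\medskip\noindent\textbf{Step 1. The weight under $m$.}
We claim that with $C_1=C\e^{-5}$,
\begin{equation}\label{step1}
\bE\int\Xi\,dm\le(1+C_1p)^n\,\bE\,m(U).
\end{equation}
The variable $m(K_\sigma\cap Q)$ is $\cF_1$-measurable. So Lemma \ref{shield} and \eqref{xi} give
\begin{equation}\label{onecube}
\E[(\xi_Q-1)\,m(Q_3)\mid\cF_0]\le C_1p\,\E[m(Q)\mid\cF_0].
\end{equation}
Let $m^*(Q)$ be defined like $\int_Q\Xi\,dm$, but keeping in $\Xi$ only the cubes contained in $Q$. Then
\[
m^*(Q)=\sum_{Q'\text{ child of }Q}m^*(Q')+(\xi_Q-1)\,m^*(Q_3).
\]
We show by induction that for $Q$ of side $b^j$,
\[
\E[m^*(Q)\mid\cF_{\cK(Q)}]\le(1+C_1p)^j\,\E[m(Q)\mid\cF_{\cK(Q)}].
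\]
For $j=0$ the two sides are equal. For $j\ge1$, condition each term of the recursion on $\cF_{\cK(Q')}$, where $Q'$ is the child appearing in that term. The factor $\xi_Q$ is measurable with respect to $\cF_{\cK(Q_3)}$. Apply the induction hypothesis, and then \eqref{onecube}. The case $Q=U$ is \eqref{step1}.

\medskip\noindent\textbf{Step 2. The weight under the volume measure.}
Put $\gamma=c\e Rp$, with $c$ a small constant. By decreasing $p$ we may assume that $\gamma\le1$. We claim that for almost every $z\in U$,
\begin{equation}\label{step2}
\bE[\phi_z\1_{z\in\tC}\,\Xi(z)^{-1}]\le CG(0,z)(1-\gamma/2)^{k(z)}.
\end{equation}
Let $\bE_z$ be the expectation obtained from $\bE$ by weighting with $\phi_z\1_{z\in\tC}$ and normalizing. The normalizing constant is at most $CG(0,z)$, so we may assume that $k=k(z)\ge1$. Let $K\subset K'$ be explorations and let $Y\ge0$ be $\cF_{K'}$-measurable. By \eqref{mass},
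\begin{equation}\label{palm}
\bE_z[Y\mid\cF_K]=\E[Yh_{K'}(z)\mid\cF_K]/h_K(z).
\end{equation}

Let $Q^1\supset\dots\supset Q^k$ be the admissible cubes whose central child contains $z$. Write $L^{(j)}$ for the side of $Q^j$, and put
\[
\xi_j=\xi_{Q^j},\qquad\mathcal H_j=\cF_{\cK(Q^j)},\qquad Y_j=(L^{(j)})^{d-2}\,h_{\cK(Q^j)}(z)^2 .
\]
The point $z$ is at distance at least $L^{(j)}/3$ from $\cK(Q^j)$. So revealing this set decreases the variance of $\phi_z$ by at most $C(L^{(j)})^{2-d}$. By \eqref{palm} and the third moment identity in \eqref{moments}, there is $C_2=C_2(d)$ with
\begin{equation}\label{drift}
\bE_z[Y_{j+1}\mid\mathcal H_j]\le Y_j/4+C_2 .
\end{equation}
The same computation started from $K=\{0\}$ gives $\bE_zY_1\le C$, because $h_{\{0\}}(z)\le C\phi_0(L^{(1)})^{2-d}$.

Suppose that $Y_j\le8C_2$, and use the notation of the previous subsection for $Q=Q^j$. By Harnack's inequality in $Q_2$, we have $h_{\cK_i}(z)\asymp h_{\cK_i}(y)$ for $i=0,1,2$. In particular $a_0\le CJ^{-\nu}$. We now fix $J$ so large that this is at most $\e^2$ and Lemma \ref{trial} holds. Note that $1-\xi_j^{-1}\ge(\xi_j-1)/2$, and that $a_2\ge R$ whenever $\xi_j>1$. By \eqref{palm}, \eqref{xi} and Lemma \ref{trial}(a),
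\begin{equation}\label{gain}
\begin{split}
\bE_z[1-\xi_j^{-1}\mid\mathcal H_j]&\ge\frac{c'}{a_0}\,\E[(\xi_j-1)a_2\mid\cF_0]\ge\frac{c'Rp}{a_0}\,\P(\Gamma\mid\cF_0)\\
&\ge\frac{c'\e Rp}{a_0}\,\E[a_1\1_\Gamma\mid\cF_0]\ge\gamma .
\end{split}
\end{equation}

Put $\beta=\gamma/(2C_2)$. Since $\xi_j\ge1$, the bounds \eqref{drift} and \eqref{gain} give, for every value of $Y_j$,
\begin{align*}
\bE_z[\xi_j^{-1}(1+\beta Y_{j+1})\mid\mathcal H_j]&\le1-\gamma\1_{Y_j\le8C_2}+\frac\gamma2+\frac{\beta Y_j}4\\
&\le(1-\gamma/2)(1+\beta Y_j).
\end{align*}
In the second line we used that $\beta Y_j/4\ge\gamma$ when $Y_j>8C_2$. The variables $\xi_1,\dots,\xi_{j-1}$ are $\mathcal H_j$-measurable. Iterating gives $\bE_z[(\xi_1\cdots\xi_{k-1})^{-1}]\le C(1-\gamma/2)^{k-1}$, which proves \eqref{step2}.

\medskip\noindent\textbf{Step 3. Conclusion.}
From here on, constants may depend on $J$. Put $\theta=\gamma/(2b^d)$. Choose $R$ so large that $\theta\ge4C_1p$. This condition does not involve $p$, since both sides are proportional to it.

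Consider a cube of side $b^j$ which does not contain $0$, but whose parent does. On this cube $G(0,z)\le Cb^{j(2-d)}$. For a uniform point $z$ of the cube, $k(z)$ is binomial with parameters $j$ and $b^{-d}$. So \eqref{step2} yields
\begin{equation}\label{A}
\bE\int_{\tC}\phi_z\,\Xi(z)^{-1}dz\le C\sum_{j=0}^nb^{2j}(1-\theta)^j\le CN^2e^{-4C_1pn}.
\end{equation}
By symmetry off the cluster, $\bE[\phi_z^3\1_{z\in\tC}]=\bE[\phi_z^3]\le CG(0,z)$. Hence
\begin{equation}\label{Bd}
\bE\int_{\tC}\phi_z^3\,dz\le CN^2 .
\end{equation}
Next, $V_0\le C\phi_0N^2$ and $\langle V\rangle_\infty\le\cE(\{0\})\le CN^{d+2}$. By \eqref{moments}, $\bE V_\infty\le CN^2$ and $\bE V_\infty^3\le CN^{d+4}$. With Lemma \ref{hadamard}, this gives
\begin{equation}\label{Cd}
\bE\,m(U)\le\bE V_\infty^2\le(\bE V_\infty)^{1/2}(\bE V_\infty^3)^{1/2}\le CN^{2+2\alpha}.
\end{equation}

Finally, integrate \eqref{Ft} over $t$, and apply H\"older's inequality together with $\Xi\ge1$:
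\begin{align*}
\bE\sum_{y\in\cC}\phi_y\,\rho(0,y)&=\bE\int_0^\infty F_t\,dt=\bE\int_{\tC}\phi_z\,e(z)\,dz\\
&\le\Big(\bE\int\Xi\,dm\Big)^{1/2}\Big(\bE\int_{\tC}\phi_z\,\Xi(z)^{-1}dz\Big)^{1/4}\Big(\bE\int_{\tC}\phi_z^3\,dz\Big)^{1/4}.
\end{align*}
By \eqref{step1} and \eqref{A}--\eqref{Cd}, this is at most $CN^{2+\alpha}e^{-C_1pn/2}$. Since $N=b^n$, the proposition follows. \qed

\section{Alexander-Orbach conjecture: Proofs of Theorems \ref{main1} and \ref{main2}}\label{sec6}

In this section we write $V(r)=|B(0,r)|$ and $R(r)=\Reff(0,\partial B(0,r))$. The passage from volume and resistance to the walk is standard; see \cite{BJKS}. We give the short argument, because our estimates carry logarithmic factors.

\begin{lemma}\label{walk}
On every infinite connected subgraph of $\Z^d$ containing $0$, for all $n\ge2$ and $r\ge1$,
\begin{gather}
np_{2n}(0,0)+R(r)\,P(\tau_r\le n)\le C\big(n/V(r)+r\big),\label{w1}\\
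p_{2n}(0,0)\ge cP(\tau_r>n)^2/V(r),\label{w2}\\
cR(r)\,V(R(r)/2)\le E\tau_r\le CrV(r),\label{w3}\\
P(x\text{ is not visited by time }\tau_r)\le\rho(0,x)/R(r).\label{w4}
\end{gather}
\end{lemma}

\begin{proof}
Let $g(x)=\sum_k(1-1/n)^kp_k(0,x)/\deg(x)$. Then $\sum_xg(x)\le n$, and the Dirichlet energy of $g$ is at most $2g(0)$. Some $x\in B(0,r)$ has $g(x)\le n/V(r)$. Summing along a geodesic gives $(g(0)-g(x))^2\le2rg(0)$. Thus $g(0)\le C(n/V(r)+r)$. Since $p_{2k}(0,0)$ is nonincreasing, $np_{2n}(0,0)\le Cg(0)$. The expected number of visits to $0$ by time $n$ is at most $Cg(0)$. Each excursion from $0$ reaches $\partial B(0,r)$ with probability $1/(\deg(0)R(r))$. This proves \eqref{w1}.

The bound \eqref{w2} is the Cauchy-Schwarz inequality for $\sum_{x\in B(0,r)}p_n(0,x)$. For \eqref{w3}, write $E\tau_r=\sum_x\deg(x)u(x)$, where $u$ is the voltage of the unit current from $0$ to $\partial B(0,r)$. We have $u\le u(0)=R(r)\le r$, and $u$ changes by at most $1$ along an edge. For \eqref{w4}, note that an excursion from $0$ visits $x$ with probability at least $1/(\deg(0)\rho(0,x))$.
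\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Proposition \ref{vol} with Lemma \ref{iic}(ii), and Proposition \ref{resist}, along dyadic scales. The error probabilities are summable, and $V$ and $R$ are nondecreasing. So $\P_{\IIC}$-almost surely, for all large $r$,
\[
r^2(\log r)^{-C}\le V(r)\le r^2(\log r)^{C},\qquad R(r)\ge r(\log r)^{-C}.
\]
The bounds on $E\tau_r$ now follow from \eqref{w3}. Taking $r=\lceil n^{1/3}\rceil$ in \eqref{w1} gives the upper bound on $p_{2n}(0,0)$. Summing it shows that the expected number of visits to $0$ by time $n$ is at most $n^{1/3}(\log n)^{C}$. As in the proof of \eqref{w1}, it follows that for every $r$,
\[
P(\tau_r\le n)\le n^{1/3}(\log n)^C/R(r).
\]

Let $r_\pm=\lceil n^{1/3}(\log n)^{\pm C'}\rceil$, with $C'$ large. The last display gives $P(\tau_{r_+}\le n)\le(\log n)^{-2}$. Together with \eqref{w2}, this proves the lower bound on $p_{2n}(0,0)$. It also shows that the range at time $n$ has size at most $V(r_+)$, except with probability $(\log n)^{-2}$.

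By \eqref{w3} and Markov's inequality, $P(\tau_{r_-}>n)\le(\log n)^{-2}$. Put $s=R(r_-)/(\log n)^2$. By \eqref{w4}, the walk visits half of $B(0,s)$ by time $\tau_{r_-}$, except with probability $2(\log n)^{-2}$. The Borel-Cantelli lemma along $n=2^k$ and the monotonicity of the range complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $U$, $N=b^n$ and $\kappa$ be as in Proposition \ref{dist}. We may assume that $\kappa<1$. Put
\[
r=N^{\alpha-\kappa},\qquad v=N^{2\alpha-\kappa},\qquad A=(U\setminus\tfrac12U)\cap\Z^d .
\]
For a continuous function $\psi\ge0$, let $F(\psi)$ be the indicator that the ball of radius $r$ around $0$ in $\{\psi>0\}$ has at most $v$ vertices. This is a decreasing function of $\psi$.

First consider the field $\phi^U$ in $U$, and the sum
\[
\Sigma=\sum_{y\in A}\E\big[\phi^U_0\phi^U_y\,F((\phi^U)^2/2);\ 0\ar y\big].
\]
By Proposition \ref{dist}, the points with $\rho(0,y)>r$ contribute at most $CN^{2-\kappa}$. When $F=1$ there are at most $v$ other points, and there are none unless $0\ar A$. Also $|\phi^U|\le\log N$ on $U$, outside an event which contributes $o(1)$. By (I1), (I4) and the identity $2\alpha-\nu=2$,
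\[
\Sigma\le CN^{2-\kappa}+CvN^{-\nu}(\log N)^2\le CN^{2-\kappa}(\log N)^2 .
\]

Now let $\phi$ be the field on $\cable$, coupled so that $|\phi^U|\le|\phi|$. Let $\zeta$ be the exit time from $U$ of the Brownian motion in (I2), and put $T_A=\sum_{y\in A}\cL^y_\zeta$. Since $F$ is decreasing, (I2) gives
\[
\E[F(\phi^2/2+\cL_\infty)\,T_A]\le\sum_{y\in A}\E\int_0^\zeta F((\phi^U)^2/2+\cL_t)\,d\cL^y_t=2\Sigma .
\]
The Brownian motion, parametrized by its total local time on $\Z^d$, is a continuous-time simple random walk. From the middle of the annulus $A$, this walk must travel a distance of order $N$ to leave $A$. By Doob's inequality, $\P(T_A\le N^{2-\kappa/2})\le CN^{-\kappa/2}$. Therefore
\[
\E F(\phi^2/2+\cL_\infty)\le CN^{-\kappa/2}(\log N)^2 .
\]
This is summable over $N=b^n$. By the Borel-Cantelli lemma and Lemma \ref{iic}(iii), $\P_{\IIC}$-almost surely
\[
V(N^{\alpha-\kappa})\ge N^{2\alpha-\kappa}\qquad\text{for all large }N=b^n .
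\]
Since $(2\alpha-\kappa)/(\alpha-\kappa)>2$ and $V$ is nondecreasing, there is $\delta_1>0$ such that $V(r)\ge r^{2+\delta_1}$ for all large $r$.

Finally, apply \eqref{w1} at a large time $n$, with $r=\lceil n^{1/(3+\delta_1)}\rceil$. This gives
\[
p_{2n}(0,0)\le Cn^{-(2+\delta_1)/(3+\delta_1)}.
\]
As $(2+\delta_1)/(3+\delta_1)>2/3$, both assertions hold for a small enough $\delta>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} S.~Alexander and R.~Orbach. Density of states on fractals: ``fractons''. \emph{J. Physique Lett.}, 43:625--631, 1982.

\bibitem{BJKS} M.~T. Barlow, A.~A. J\'arai, T.~Kumagai and G.~Slade. Random walk on the incipient infinite cluster for oriented percolation in high dimensions. \emph{Comm. Math. Phys.}, 278:385--431, 2008.

\bibitem{Bo} J.~Bourgain. On the Hausdorff dimension of harmonic measure in higher dimension. \emph{Invent. Math.}, 87:477--483, 1987.

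\bibitem{CCF} M.~Cabezas, D.~A. Croydon and A.~Fribergh. Scaling limits of random walks on critical percolation clusters. arXiv:2612.14042.

\bibitem{CD1} Z.~Cai and J.~Ding. One-arm exponent of critical level-set for metric graph Gaussian free field in high dimensions. arXiv:2307.04434.

\bibitem{CD2} Z.~Cai and J.~Ding. One-arm probabilities for metric graph Gaussian free fields below and at the critical dimension. arXiv:2406.02397.

\bibitem{CD3} Z.~Cai and J.~Ding. Incipient infinite clusters and volume growth for Gaussian free fields and loop soups on metric graphs. arXiv:2412.05709.

\bibitem{CD4} Z.~Cai and J.~Ding. Separation and cut edge in macroscopic clusters for metric graph Gaussian free fields. arXiv:2510.20516.

\bibitem{DW} J.~Ding and M.~Wirth. Percolation for level-sets of Gaussian free fields on metric graphs. \emph{Ann. Probab.}, 48:1411--1435, 2020.

\bibitem{DPR} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Cluster capacity functionals and isomorphism theorems for Gaussian free fields. \emph{Probab. Theory Related Fields}, 183:255--313, 2022.

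\bibitem{GJ} S.~Ganguly and K.~Jing. Critical level set percolation for the GFF in $d>6$: comparison principles and some consequences. arXiv:2412.17768.

\bibitem{GN} S.~Ganguly and K.~Nam. The ant on loops: Alexander-Orbach conjecture for the critical level set of the Gaussian free field. arXiv:2403.02318.

\bibitem{JN} A.~A. J\'arai and A.~Nachmias. Electrical resistance of the low dimensional critical branching random walk. \emph{Comm. Math. Phys.}, 331:67--109, 2014.

\bibitem{Ke} H.~Kesten. Subdiffusive behavior of random walk on a random cluster. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 22:425--487, 1986.

\bibitem{KN} G.~Kozma and A.~Nachmias. The Alexander-Orbach conjecture holds in high dimensions. \emph{Invent. Math.}, 178:635--654, 2009.

\bibitem{LL} G.~F. Lawler and V.~Limic. \emph{Random walk: a modern introduction}. Cambridge University Press, 2010.

\bibitem{Lu} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.}, 44:2117--2146, 2016.

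\bibitem{LW} T.~Lupu and W.~Werner. The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph. \emph{Probab. Theory Related Fields}, 171:775--818, 2018.

\bibitem{MR} M.~B. Marcus and J.~Rosen. \emph{Markov processes, Gaussian processes, and local times}. Cambridge University Press, 2006.

\bibitem{Ne} Z.~Neroli. Iterated graph systems (III): Alexander-Orbach conjecture on hierarchical lattices. arXiv:2610.16875.

\bibitem{We1} W.~Werner. On clusters of Brownian loops in $d$ dimensions. In \emph{In and Out of Equilibrium 3: Celebrating Vladas Sidoravicius}, pages 797--817, 2021.

\bibitem{We2} W.~Werner. A switching identity for cable-graph loop soups and Gaussian free fields. arXiv:2502.06754.

\end{thebibliography}

\end{document}
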